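\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\px}{\partial_x}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Global controllability of KP-II in arbitrary time]{Global internal controllability in arbitrary time for the Kadomtsev--Petviashvili II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nonlinear KP-II equation on $\T^2$ is shown to be exactly controllable, between states of any size and in any positive time, from every open set that meets all horizontal circles. The geometric condition is sharp: if the control is multiplied by a continuous weight vanishing on one horizontal circle, the reachable set is meagre. The proof also gives global exact controllability of the periodic KdV equation in arbitrarily small time, which answers a question of Laurent, Rosier and Zhang.
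\end{abstract}

\maketitle

\section{Introduction}

The Kadomtsev--Petviashvili II (KP-II) equation
\[
\px(\partial_tu+\px^3u+u\px u)+\partial_y^2u=0
\]
is a two-dimensional extension of the Korteweg--de Vries (KdV) equation for long waves with weak transverse variation \cite{KP}. Its Cauchy problem on $\T^2$ was solved globally in $H^s$, $s\ge0$, by Bourgain \cite{B93}. Molinet, Saut and Tzvetkov \cite{MST} treated partially periodic data.

Let $H^s_0=H^s_0(\T^2)$ be the space of real functions in $H^s(\T^2)$ with zero mean in $x$ for almost every $y$, and let $L^2_0=H^0_0$. On these spaces $\px^{-1}$ is the Fourier multiplier $1/(ik)$. We consider the control system
\begin{equation}\label{KP}
\begin{cases}
\partial_tu+\px^3u+\px^{-1}\partial_y^2u+u\px u=f,\qquad (t,x,y)\in(0,T)\times\T^2,\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
The force $f$ must be supported in a given open set $\omega\subset\T^2$ and have zero mean in $x$. The problem is to choose it so that $u(T)$ equals a given state $u_1$.

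Rivas and Sun \cite{RS} solved this problem when $\omega$ is a vertical strip and $u_0,u_1$ are small. They also showed that the linearized equation is not controllable from a horizontal strip. Later works on KP equations concern linear models \cite{Sun,CGM}, or small data for a fifth-order model \cite{CN}. Our first result removes the smallness of the data while keeping the time arbitrary. It also replaces the strip by any open set satisfying
\begin{equation}\label{H}
\omega\cap(\T\times\{y\})\neq\emptyset\qquad\text{for every }y\in\T.
\end{equation}
For example, $\omega$ may be a union of small disjoint discs.

\begin{theorem}\label{main}
Let $\omega\subset\T^2$ be an open set satisfying \eqref{H}, and let $s\ge0$. For every $T>0$ and all $u_0,u_1\in H^s_0$, there exists $f\in L^2(0,T;H^s_0)$, supported in a compact subset of $[0,T]\times\omega$, such that the solution of \eqref{KP} satisfies $u(T)=u_1$.
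\end{theorem}

To our knowledge, this is new even for data independent of $y$. For the periodic KdV equation, Russell and Zhang \cite{RZ} proved local controllability in any time, and Niu, Wang and Xiang \cite{NWX} extended it to measurable control sets. Laurent, Rosier and Zhang \cite{LRZ} controlled large data in a time depending on their size, and asked whether this dependence can be removed \cite[Remark 1.5(i)]{LRZ}. On an interval, Chapouly \cite{Ch} obtained global controllability in small time with the help of an additional force, constant in space, acting on the whole domain. We show that a localized force suffices.

\begin{theorem}\label{kdv}
Let $\omega\subset\T$ be open and nonempty, $s\geq0$ and $T>0$. For all real $u_0,u_1\in H^s(\T)$ with the same mean, there exists $f\in L^2(0,T;H^s(\T))$, with zero mean in $x$ and support in a compact subset of $[0,T]\times\omega$, such that the solution of
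$\partial_tu+\px^3u+u\px u=f$, $u(0)=u_0$, satisfies $u(T)=u_1$.
\end{theorem}

In the opposite direction, the linear obstruction found in \cite{RS} persists for the nonlinear equation, however large the control and the time may be.

\begin{theorem}\label{negative}
Let $\varrho\in C(\T)$ be real and vanish at some point, and let $u_0\in L^2_0$. The set of states $u(T)$ reached by \eqref{KP} with $T>0$ and $f=\varrho(y)h$, $h\in L^2(0,T;L^2_0)$, is meagre in $L^2_0$.
\end{theorem}

Together these results give a complete criterion. For a continuous weight $g\ge0$ on $\T^2$, set
\[
\mathcal Gh(x,y)=g(x,y)\Big(h(x,y)-\frac{\int_\T g(x',y)h(x',y)\,dx'}{\int_\T g(x',y)\,dx'}\Big),
\]
with $\mathcal Gh(\cdot,y)=0$ when $g(\cdot,y)\equiv0$. For $g=g(x)$ of integral one, this is the control operator of \cite{RS}.

\begin{corollary}\label{criterion}
For \eqref{KP} with $f=\mathcal Gh$, $h\in L^2((0,T)\times\T^2)$, the following are equivalent.
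\begin{enumerate}
\item The set $\omega=\{g>0\}$ satisfies \eqref{H}.
\item Every $u_0\in L^2_0$ can be steered to every $u_1\in L^2_0$ in every time $T>0$.
\item For some $u_0\in L^2_0$, the set of states reachable in finite time has nonempty interior in $L^2_0$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not estimate the size of the control as $T\to0$, and we do not treat control regions that are only measurable.
\end{remark}

The mechanism behind Theorem \ref{main} is as follows. From $\omega$ we create the wave $2N\alpha(t)\cos(Nx+N^3t)$, with $N$ large. It travels horizontally at speed $3N^2$, so under \eqref{H} it fills the torus almost instantly. Its self-interaction exerts on the rest of the solution a force equal to $-\frac13(\alpha^2)'$ outside $\omega$. This force produces a strong current, which carries the initial state through $\omega$, where it is removed. The difficulty is that the wave is large: a direct energy estimate loses a factor $e^{CN^2}$. We obtain stability uniformly in $N$ by combining a normal form with a viscous feedback supported in $\omega$.

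Several ingredients have precedents. The use of a spatially constant force to create a current is Chapouly's application \cite{Ch} of Coron's return method \cite{Co}. Generating new forces through the nonlinearity is in the spirit of Agrachev and Sarychev \cite{AS}. The normal form is that of Shatah \cite{Sh}, used for KdV in \cite{BIT,ET}. A localized parabolic feedback was used for the Benjamin--Ono equation by Linares and Rosier \cite{LR}. Finally, a criterion of the type \eqref{H} for the linear equation is suggested, without proof, in comments in the source file of \cite{RS}.

Section 2 collects the notation and the Cauchy theory. Section 3 treats the linear problem and derives two local results. Theorems \ref{main} and \ref{kdv} are proved in Section 4, and Theorem \ref{negative} and Corollary \ref{criterion} in Section 5.

\section{Notations and Preliminaries}

We take $\T=\R/2\pi\Z$, and norms are computed with the normalized measure. The mean of $u$ in $x$ is denoted by $[u]$, and $\Pi u=u-[u]$. Frequencies are written $\xi=(k,l)\in\Z^2$, always with $k\ne0$, and $\Pi_n$ is the projection on $|\xi|\le n$. Set
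\[
P=\partial_t+\px^3+\px^{-1}\partial_y^2,\qquad \varphi(\xi)=k^3-\frac{l^2}{k}.
\]
The group $S(t)$ solving $Pu=0$ is the Fourier multiplier $e^{it\varphi(\xi)}$.

We use the following estimates from Bourgain's theory. They are stated in \cite[Propositions 2.3 and 2.4]{RS}, where $X^s$ and $Y^s$ are denoted by $X_T^{s,\pm\frac12,b_1}\cap Z_T^{s,\pm\frac12}$, with $\frac14<b_1<\frac38$. The embeddings follow from the definitions of these norms.

\begin{proposition}[\cite{B93}, see also \cite{MST,RS}]\label{cauchy}
Let $s\ge0$. For intervals $I=[t_0,t_1]$ of length at most one, there are Banach spaces $X^s(I)\subset C(I;H^s_0)$ and $Y^s(I)\supset L^2(I;H^s_0)$, defined by restriction, such that
\begin{align}
\Big\|S(t-t_0)u_0+\int_{t_0}^tS(t-t')F(t')\,dt'\Big\|_{X^s(I)}&\le C\big(\|u_0\|_{H^s}+\|F\|_{Y^s(I)}\big),\label{lin}\\
\|\px(uv)\|_{Y^s(I)}&\le C|I|^\nu\|u\|_{X^s(I)}\|v\|_{X^s(I)}.\label{bil}
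\end{align}
Here $\nu>0$, $C$ and the embedding constants are independent of $I$. If $u\in X^0(I)$, then $S(-t)u(t)$ has an extension to $H^{1/2}(\R;L^2_0)$ of norm at most $C\|u\|_{X^0(I)}$.
\end{proposition}

We recall the standard consequences. If $\|u_0\|_{H^s}+\|f\|_{L^2H^s}<R$, $T\le1$ and $T^\nu R$ is small, then \eqref{KP} has a solution in $X^s([0,T])$, of norm at most $CR$, which is a $C^1$ function of $(u_0,f)$. Solutions are unique among functions that lie in $X^0$ on each interval of a finite partition of $[0,T]$; in particular, they can be concatenated. They are global, they satisfy $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}+\|f\|_{L^1L^2}$, and they are smooth when the data are smooth.

When $k_1$, $k_2$ and $k=k_1+k_2$ are nonzero, the resonance function is
\begin{equation}\label{res}
\Omega(\xi_1,\xi_2):=\varphi(\xi_1+\xi_2)-\varphi(\xi_1)-\varphi(\xi_2)=3k_1k_2k+\frac{(l_1k_2-l_2k_1)^2}{k_1k_2k}.
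\end{equation}
The two terms have the same sign, so that
\begin{equation}\label{symb}
\Big|\frac{k}{\Omega(\xi_1,\xi_2)}\Big|\le\frac1{3|k_1k_2|}.
\end{equation}
For functions with zero mean in $x$, define
\[
\widehat{B(v,w)}(\xi)=\sum_{\xi_1+\xi_2=\xi}\frac{k}{\Omega(\xi_1,\xi_2)}\,\widehat v(\xi_1)\widehat w(\xi_2).
\]
The symbol is even, so $B$ preserves real functions. Comparing Fourier coefficients gives
\begin{equation}\label{NF}
PB(v,w)=B(Pv,w)+B(v,Pw)-\px(vw).
\end{equation}

In Sections 3 and 4 we assume \eqref{H}. By compactness there is $\chi_0\in C_c^\infty(\omega)$ with $[\chi_0](y)>0$ for every $y$. We fix
\[
\chi=\chi_0/[\chi_0],\qquad q=1-\chi,\qquad\text{so that}\quad[\chi]=1,\quad[q]=0.
\]
We also fix a compact neighborhood $\omega_0\subset\omega$ of $\supp\chi$. The space of $f\in L^2(0,T;H^s_0)$ supported in $[0,T]\times\omega_0$ is denoted by $\mathcal U_T$.

\section{Linear and local controllability}

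Define $\Lambda:\mathcal U_T\to H^s_0$ and $J_T:H^s_0\to\mathcal U_T$ by
\[
\Lambda f=\int_0^TS(T-t)f(t)\,dt,\qquad (J_T\psi)(t)=\frac1T\px\big(\chi\,\px^{-1}S(t-T)\psi\big).
\]
With $C$ independent of $T$, we have
\begin{equation}\label{J}
\|J_T\psi\|_{L^1(0,T;H^s)}\le C\|\psi\|_{H^s}.
\end{equation}

\begin{lemma}\label{compact}
The operator $K_T=I-\Lambda J_T$ is compact on $H^s_0$.
\end{lemma}

\begin{proof}
We have $K_T\psi=\frac1T\int_0^TS(t)\px(q\,\px^{-1}S(-t)\psi)\,dt$. Expanding $q$, we get $K_T=\sum_{\xi_1}\widehat q(\xi_1)K_{\xi_1}$, where $k_1\neq0$ and $K_{\xi_1}$ sends the mode $\xi$ to the mode $\xi+\xi_1$ with coefficient
\[
\frac{k+k_1}{k}\cdot\frac1T\int_0^Te^{it(\varphi(\xi_1)+\Omega(\xi_1,\xi))}\,dt
\]
(zero if $k+k_1=0$). For fixed $\xi_1$, \eqref{res} shows that $|\Omega(\xi_1,\xi)|\to\infty$ as $|\xi|\to\infty$: use the first term if $|k|\to\infty$, and the second if $k$ stays bounded. Thus the coefficient tends to zero and $K_{\xi_1}$ is compact. Its norm is at most $C\langle\xi_1\rangle^{s+1}$, so the series converges in norm.
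\end{proof}

\begin{proposition}\label{local}
Let $0<T\le1$. The map $\Lambda:\mathcal U_T\to H^s_0$ is onto. Consequently, there is $\eta>0$ such that every $u_0\in H^s_0$ with $\|u_0\|_{H^s}<\eta$ is steered to $0$ by \eqref{KP} with some $f\in\mathcal U_T$.
\end{proposition}

\begin{proof}
The range of $\Lambda$ contains the range $\mathcal V$ of $\Lambda J_T$, which is closed and of finite codimension by Lemma \ref{compact}. Hence it is closed. Let $\psi\in H^{-s}$, with $[\psi]=0$, annihilate it. We use small translations, as is also done in \cite{NWX}.

Small spatial translates of $J_T\psi'$ belong to $\mathcal U_T$ for every $\psi'\in H^s_0$, and $\Lambda$ commutes with translations. Therefore all small translates of $\psi$ lie in the annihilator of $\mathcal V$, which has finite dimension. The functions $a\mapsto e^{ia\cdot\xi}$ are linearly independent on any ball of $\R^2$. So if $\widehat\psi$ is nonzero at $n$ points, these translates span a space of dimension at least $n$. It follows that $\psi$ is a trigonometric polynomial.

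Testing with $f=\px F$, for $F$ smooth and supported in $(0,T)\times\operatorname{int}\omega_0$, we see that the analytic function $\px S(t-T)\psi$ vanishes on an open set. Thus $\psi=0$ and $\Lambda$ is onto. The last assertion follows from the implicit function theorem, since $\Lambda$ is the derivative of $u(T)$ with respect to $f$ at $(u_0,f)=(0,0)$.
\end{proof}

The next result lets us replace a large rough state by a smooth one.

\begin{proposition}\label{smooth}
Let $u_0\in H^s_0$. For every sufficiently small $T>0$, there is $f\in\mathcal U_T$ such that the solution of \eqref{KP} is a trigonometric polynomial at time $T$.
\end{proposition}

\begin{proof}
Let $R=\|u_0\|_{H^s}+1$ and take $T^\nu R$ small. Write $\Psi(f)=u(T)$. We claim that
\begin{equation}\label{dPsi}
\|\Psi'(0)f-\Lambda f\|_{H^s}\le CRT^\nu\|f\|_{L^1(0,T;H^s)}.
\end{equation}
Since $\Psi'(0)f$ depends continuously on $(u_0,f)\in H^s_0\times L^2H^s_0$, we may assume that $u_0$ and $f$ are smooth. The uncontrolled solution $\bar u$ is then smooth. By the energy method, $Pz+\px(\bar uz)=0$ has a propagator $\bar S(t,t')$ preserving smooth functions, and
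$\Psi'(0)f=\int_0^T\bar S(T,t')f(t')\,dt'$.
Estimates \eqref{lin} and \eqref{bil} on $[t',T]$ give first $\|\bar S(\cdot,t')\psi\|_{X^s}\le C\|\psi\|_{H^s}$, and then
\[
\|\bar S(T,t')\psi-S(T-t')\psi\|_{H^s}\le CRT^\nu\|\psi\|_{H^s}.
\]
This proves \eqref{dPsi}.

By \eqref{J} and \eqref{dPsi}, $\|\Psi'(0)J_T-(I-K_T)\|\le\frac14$ for $T$ small. Fix such a $T$, and choose $n$ with $\|(I-\Pi_n)K_T\|\le\frac14$. The map $\psi\mapsto(I-\Pi_n)\Psi(J_T\psi)$, defined near $0$ in $(I-\Pi_n)H^s_0$ with values in that space, has an invertible derivative at $0$. Its image thus contains a nonempty open set, and hence a trigonometric polynomial. For the corresponding $\psi$, the state $\Psi(J_T\psi)$ is a trigonometric polynomial.
\end{proof}

\section{Global controllability of the nonlinear equation}

\subsection{Reduction to approximate controllability of smooth data}

Fix an integer $m\ge\max(s,3)$. The main step is the following.

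\begin{proposition}\label{approx}
Let $u_0\in L^2_0$ be smooth and let $T,\eta>0$. There exist $\delta\in(0,T)$ and $f\in L^2(0,\delta;H^m_0)$, supported in $[0,\delta]\times\supp\chi$, such that the solution of \eqref{KP} satisfies $\|u(\delta)\|_{H^m}<\eta$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T_1=\min(T/6,1)$, and let $\eta$ be given by Proposition \ref{local} for the time $T_1$. Apply successively Propositions \ref{smooth}, \ref{approx} and \ref{local}, each during a time at most $T_1$, and then take $f=0$. This steers $u_0$ to $0$ at time $T/2$.

If $u$ solves \eqref{KP} with force $f$, then $u(T-t,-x,y)$ solves it with force $-f(T-t,-x,y)$. The reflection of $\omega$ in $x$ also satisfies \eqref{H}. We steer $u_1(-x,y)$ to $0$ in time $T/2$ from the reflected set and apply this symmetry. The result is a control supported in $\omega$ which steers $0$ to $u_1$ on $[T/2,T]$.
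\end{proof}

To prove Proposition \ref{approx}, we first control an auxiliary system containing a force that is not localized. We then reproduce this force, up to a small error, by a high-frequency wave. Finally, we correct the error.

\subsection{An auxiliary control system}

\begin{lemma}\label{aux}
Let $u_0,T,\eta$ be as in Proposition \ref{approx}. There exist $\delta\in(0,\min(T,1))$, a real $\alpha\in C_c^\infty(0,\delta)$, and smooth real functions $v,f_*$ on $[0,\delta]\times\T^2$ with $[v]=[f_*]=0$ and $\supp f_*\subset[0,\delta]\times\supp\chi$, such that
\begin{equation}\label{eff}
Pv+v\px v+\tfrac13(\alpha^2)'q=f_*,\qquad v(0)=u_0,\qquad\|v(\delta)\|_{H^m}<\eta/2.
\end{equation}
\end{lemma}

\begin{proof}
For $\delta>0$, choose $\alpha\in C_c^\infty(0,\delta)$ with $\int\alpha^2=6\pi$. Put $\mu=-\alpha^2/3$ and $X(t)=\int_0^t\mu$, so that $X$ decreases from $0$ to $-2\pi$. Let $\rho=\px^{-1}\partial_y^2q$ and
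\begin{gather*}
H(a,x,y)=\frac1{2\pi}\px\big(\chi(x+a,y)\,\px^{-1}u_0(x,y)\big)-\rho(x+a,y),\\
w_*(t)=u_0+\int_0^{X(t)}H(a,\cdot)\,da.
\end{gather*}
Since $[\chi]=1$ and $[\rho]=0$, we have $w_*(\delta)=0$. Moreover, $w_*(t)$ is bounded in every Sobolev space, uniformly in $t$ and $\delta$.

Let $w$ be the smooth solution of $Pw+w\px w=\mu(t)H(X(t),\cdot)$, $w(0)=u_0$. The difference $d=w-w_*$ satisfies $d(0)=0$ and
\[
Pd+\px(w_*d)+d\,\px d=-(\px^3+\px^{-1}\partial_y^2)w_*-w_*\px w_*.
\]
As $m\ge3$, the usual $H^m$ energy estimate gives $\frac d{dt}\|d\|_{H^m}\le C(1+\|d\|_{H^m}^2)$, with $C$ independent of $\delta$. Hence $\|w(\delta)\|_{H^m}\le C\delta<\eta/2$ for $\delta$ small.

Write $F^X(t,x,y)=F(t,x-X(t),y)$ and set $v=\mu q+w^X$. Then $v(0)=u_0$, $v(\delta)=w(\delta)$, and
\[
Pv+v\px v=\mu'q+\mu(\px^3q+\rho)+\mu^2q\,\px q-\mu\,\px(\chi w^X)+(Pw+w\px w)^X.
\]
The term $\mu\rho$ is cancelled by the second term of $H$. Thus \eqref{eff} holds with
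\[
f_*=\mu\,\px\Big(\px^2q+\frac\mu2q^2-\chi w^X+\frac1{2\pi}\chi\,(\px^{-1}u_0)^X\Big).
\]
This function has zero mean in $x$, and it vanishes outside $\supp\chi$, where $q=1$.
\end{proof}

From now on $\delta,\alpha,v,f_*$ are fixed, and constants may depend on them. We fix $\delta_0<\delta$ such that $\alpha=0$ on $[\delta_0,\delta]$.

\subsection{Construction of an approximate solution}

Let $E^\sigma$ be the space of real distributions with zero mean in $x$ and finite norm
\[
|z|_\sigma^2=\sum_\xi|k|^{2\sigma}\langle l\rangle^{2m}|\widehat z(\xi)|^2.
\]
Note that $E^m\subset H^m_0$. For a large integer $N$, put
\[
\theta=Nx+N^3t,\qquad W=2N\alpha(t)\cos\theta.
\]

\begin{lemma}\label{wkb}
There are smooth real functions $U=W+V$, $f_0$ and $r$ on $[0,\delta]\times\T^2$, with zero mean in $x$ and $\supp f_0\subset[0,\delta]\times\supp\chi$, such that
\begin{equation}\label{appr}
PU+U\px U=f_0+r,\qquad \sup_t|r(t)|_{-1}\le\frac CN,\qquad \sum_{j\le m}\|\partial_y^jV\|_{L^\infty}\le C,
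\end{equation}
with $C$ independent of $N$. Moreover $U(0)=u_0$, and $U=v$, $r=0$ on $[\delta_0,\delta]$.
\end{lemma}

\begin{proof}
In this proof, $O(N^p)$ denotes a function of $(t,x,y)$ each of whose derivatives is bounded by a constant times $N^p$. If $R=O(1)$ and $j\neq0$, integration by parts in $x$ gives
\begin{equation}\label{osc}
[Re^{ij\theta}]=O(N^{-p})\quad\text{for every }p,\qquad|\Pi(Re^{ij\theta})|_{-1}\le C/N.
\end{equation}
Consider $U^\sharp=\sum_{|j|\le4}a_je^{ij\theta}$, where $a_{-j}=\overline{a_j}$ and
\[
a_0=v,\qquad a_1=N\alpha+i\alpha b+\frac\gamma N,\qquad a_j=\sum_{p=j-2}^2N^{-p}a_{jp}\quad(j=2,3,4).
\]
The smooth functions $a_{jp}$ do not depend on $N$ and are chosen below, while
\begin{equation}\label{bgamma}
b=\frac13\px^{-1}\Big(v+\frac{\alpha^2}6q\Big),\qquad\gamma=-\frac{\alpha b^2}2+\frac{\alpha'}3\px^{-1}q.
\end{equation}
Set $a_j=0$ for $|j|>4$. Then $(\partial_t+\px^3)U^\sharp+U^\sharp\px U^\sharp=\sum_{|j|\le8}R_je^{ij\theta}$, with
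\begin{gather*}
R_j=\big(i(j-j^3)N^3-3j^2N^2\px+3ijN\px^2+\px^3+\partial_t\big)a_j+(ijN+\px)Q_j,\\
Q_j=\frac12\sum_{j_1+j_2=j}a_{j_1}a_{j_2}.
\end{gather*}

\emph{The harmonics $j\ge2$.} Since $a_j=O(N^{2-|j|})$ for $j\neq0$ and $a_0=O(1)$, we have $R_j=O(N^{5-j})$. In particular $R_j=O(1)$ for $j\ge5$. For $j=2,3,4$ and $j-2\le p\le2$, the coefficient of $N^{3-p}$ in $R_j$ is $i(j-j^3)a_{jp}$ plus an expression involving only $v,\alpha,b,\gamma$ and the $a_{j'p'}$ with $p'<p$. We define the $a_{jp}$ for $p=0,1,2$ in turn so that these coefficients vanish. Then $R_j=O(1)$ for all $j\ge2$. As $Q_2=\frac12N^2\alpha^2+iN\alpha^2b+O(1)$, the first two equations for $j=2$ give
\begin{equation}\label{a2}
a_2=\frac{\alpha^2}6+\frac{i\alpha^2b}{3N}+O(N^{-2}).
\end{equation}
On any time interval where $\alpha$ vanishes identically, so do all $a_j$ with $j\ne0$.

\emph{The first harmonic.} Put $\tilde v=v+\alpha^2/6$. By \eqref{a2},
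\[
Q_1=va_1+a_2\overline{a_1}+O(N^{-1})=\alpha\tilde v\,(N+ib)+O(N^{-1}).
\]
Therefore
\[
R_1=iN^2\alpha(\tilde v-3b_x)+N\big(\alpha'-3\gamma_x+\alpha(\tilde v-3b_x)_x-\alpha\tilde vb\big)+O(1).
\]
By \eqref{bgamma}, $\tilde v-3b_x=\alpha^2\chi/6$ and $-3\gamma_x=3\alpha bb_x-\alpha'q$. Hence $R_1=\Gamma+O(1)$, where
\[
\Gamma=\frac{iN^2\alpha^3}6\chi+N\Big(\alpha'\chi+\frac{\alpha^3}6(\chi_x-b\chi)\Big)
\]
vanishes outside $\supp\chi$.

\emph{The zero harmonic.} By \eqref{bgamma} and \eqref{a2},
\[
Q_0=\frac{v^2}2+\sum_{j\geq1}|a_j|^2=\frac{v^2}2+N^2\alpha^2+\frac{\alpha^4}{36}+\frac{(\alpha^2)'}3\px^{-1}q+O(N^{-1}).
\]
Thus \eqref{eff} gives $R_0+\px^{-1}\partial_y^2v=f_*+O(N^{-1})$.

\emph{Conclusion.} Let $\tilde\Gamma=2\operatorname{Re}(\Gamma e^{i\theta})$, and set
\[
U=\Pi U^\sharp,\qquad f_0=f_*+\tilde\Gamma-\chi[\tilde\Gamma],\qquad r=PU+U\px U-f_0.
\]
By \eqref{osc}, $[U^\sharp]$ and $[\tilde\Gamma]$ are $O(N^{-p})$ for every $p$. Since $r=\Pi r$, we obtain
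\[
r=2\operatorname{Re}\Pi\Big((R_1-\Gamma)e^{i\theta}+\sum_{j\ge2}R_je^{ij\theta}\Big)+\px^{-1}\Pi\sum_{j\ne0}(\partial_y^2a_j)e^{ij\theta}+O(N^{-1}).
\]
The only large term of the amplitudes, $N\alpha$, is independent of $y$. So $\partial_y^2a_j=O(1)$, and \eqref{osc} gives the bound on $r$. All amplitudes of $U^\sharp-W$ are $O(1)$, and $\theta$ does not depend on $y$, which gives the bound on $V$. The last assertions hold because $\alpha$ vanishes near $0$ and on $[\delta_0,\delta]$.
\end{proof}

\subsection{Uniform stability}

We look for a solution $u=U+z$ of \eqref{KP} with force $f_0+f_1$. The equation for $z$ is
\begin{equation}\label{zeq}
Pz+\px(Wz)=f_1-r-\px\big(Vz+\tfrac12z^2\big),\qquad z(0)=0.
\end{equation}
The large term $\px(Wz)$ will be removed with the operators
\[
Az=B(W,z),\qquad A'z=B(PW,z),\qquad Dz=A\,\px(Wz).
\]
Here $PW=2N\alpha'\cos\theta$. Below, $C$ is independent of $N$ and $t$, while $C_N$ may depend on $N$.

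\begin{lemma}\label{ops}
For $N$ large, the following hold.
\begin{enumerate}
\item $|Az|_0+|A'z|_0\le C|z|_{-1}$, and $I-A$ is invertible on $E^0$, with inverse of norm at most $C$.
\item If $z=(I-A)^{-1}\tilde z$, then $\|z\|_{L^\infty_xH^m_y}\le C|\tilde z|_1$.
\item If $z=(I-A)^{-1}\tilde z$, then $Dz=D_1+D_2$, where $|D_1|_{-1}\le C|\tilde z|_0$ and $|D_2|_0\le C|\tilde z|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
All these operators preserve $l$, so the weight $\langle l\rangle^m$ plays no role. In particular, the proof of (1) also shows that $I-A$ is invertible on $L^2_0$.

(1) By \eqref{symb}, $A$ and $A'$ send the mode $(k,l)$ to the modes $(k\pm N,l)$ with coefficients at most $C/|k|$. This is the first bound. Since $|k|\,|k\pm N|\ge N/2$ whenever both factors are nonzero, we also have $|Az|_{-1}\le CN^{-1}|z|_0$. Thus $A^2$ has norm at most $C/N$ on $E^0$, and $(I-A)^{-1}=(I+A)(I-A^2)^{-1}$.

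(2) We have $z=\tilde z+Az$. Let $z_k(y)$ denote the Fourier coefficients in $x$. By the Cauchy--Schwarz inequality,
\[
\sum_k\|z_k\|_{H^m_y}\le\sum_k\|\tilde z_k\|_{H^m_y}+C\sum_k|k|^{-1}\|z_k\|_{H^m_y}\le C(|\tilde z|_1+|z|_0)\le C|\tilde z|_1.
\]

(3) For signs $\iota,\iota'\in\{\pm1\}$, put $k'=k+\iota N$ and $k''=k'+\iota'N$. By \eqref{res}, the corresponding part of $D$ sends the mode $(k,l)$ to the mode $(k'',l)$ with coefficient
\[
i\iota'N\alpha^2e^{i(\iota+\iota')N^3t}\,\lambda\Big(\frac l{k'k''}\Big),\qquad\lambda(\tau)=\frac1{3+\tau^2}.
\]
This part is absent if $k'k''=0$. All coefficients are at most $CN$.

The two parts with $\iota'=-\iota$ form a Fourier multiplier. For $|k|\le N/2$ its symbol is
\[
iN\alpha^2\Big(\lambda\Big(\frac l{k(N-k)}\Big)-\lambda\Big(\frac l{k(N+k)}\Big)\Big).
\]
Since $|\tau\lambda'(\tau)|\le1$, the modulus is at most $CN\big|\log\frac{N+k}{N-k}\big|\le C|k|$. For $|k|>N/2$ the bound $C|k|$ is immediate. So this multiplier maps $E^0$ to $E^{-1}$ with norm at most $C$. The same is true for the parts with $\iota'=\iota$ and $|k''|\ge N/2$. We call the sum of these contributions $D_1$.

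In the remainder $D_2$ we have $\iota'=\iota$ and $|k''|<N/2$, hence $|k|>3N/2$. At such frequencies $Az$ involves only modes of $z$ with $|k|>N/2$, for which the coefficients of $A$ are at most $C/N$. Therefore
\[
|D_2|_0\le CN\,\big|\mathbf 1_{|k|>3N/2}(\tilde z+Az)\big|_0\le C(|\tilde z|_1+|z|_0)\le C|\tilde z|_1.\qedhere
\]
\end{proof}

The remaining terms lose one derivative in $x$. We recover it with a viscosity supported in $\omega$, which a second normal form spreads over the whole torus. Let
\[
G\zeta=B(q,\px\zeta),\qquad G'\zeta=B(Pq,\px\zeta).
\]
By \eqref{symb}, the bilinear operator $B(\cdot,\px\,\cdot)$ has a bounded symbol. As $q$ is smooth, $G$ and $G'$ are bounded on $L^2_0$ and on every $E^\sigma$. We fix $\varepsilon>0$, independent of $N$, such that $\varepsilon G$ has norm at most $\frac13$ on $L^2_0$ and on $E^\sigma$ for $\sigma=-1,0,\dots,m+2$. On these spaces,
\begin{equation}\label{Ginv}
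\|(I+\varepsilon G)^{-1}-I\|\le\tfrac12.
\end{equation}

\begin{proof}[Proof of Proposition \ref{approx}]
\emph{Step 1: change of unknown.} We seek $z$ and $f_1$ in the form
\begin{equation}\label{change}
(I-A)z=(I+\varepsilon G)\zeta,\qquad f_1=\varepsilon\,\px(\chi\,\px\zeta).
\end{equation}
Then $f_1$ has zero mean in $x$ and vanishes outside $\supp\chi$. By \eqref{NF},
\begin{align*}
P(I-A)z&=(I-A)\big(Pz+\px(Wz)\big)+(D-A')z,\\
P(I+\varepsilon G)\zeta&=(I+\varepsilon G)P\zeta+\varepsilon G'\zeta-\varepsilon\,\px(q\,\px\zeta).
\end{align*}
Since $\chi+q=1$ and $I-A$ is invertible, \eqref{zeq} is equivalent to
\begin{equation}\label{zeta}
P\zeta=(I+\varepsilon G)^{-1}\big(\varepsilon\px^2\zeta+F\big),\qquad\zeta(0)=0,
\end{equation}
where $F$ is the function of $t$ and $\zeta$ given by
\[
F=-\varepsilon G'\zeta-Af_1+(D-A')z-(I-A)\Big(r+\px\big(Vz+\tfrac12z^2\big)\Big).
\]
We solve \eqref{zeta} by the Galerkin method: we require $\zeta=\Pi_n\zeta$ and apply $\Pi_n$ to the right-hand side. The estimates of Steps 2 and 3 concern this ordinary differential equation and are uniform in $n$.

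\emph{Step 2: an estimate uniform in $N$.} By Lemma \ref{ops}(1), $|z|_0\le C|\zeta|_0$, the operator $I-A$ has norm at most $C$ on $E^{-1}$, and
\[
|Af_1|_0\le C|f_1|_{-1}\le C|\zeta|_1.
\]
By \eqref{appr}, $|\px(Vz)|_{-1}\le C|\zeta|_0$. As $H^m_y$ is an algebra, Lemma \ref{ops}(2) gives
\[
|\px(z^2)|_{-1}\le C\|z\|_{L^\infty_xH^m_y}|z|_0\le C|\zeta|_1|\zeta|_0.
\]
Together with Lemma \ref{ops}(3), this shows that $F=F_1+F_2$, with
\[
|F_1|_{-1}\le C\big(N^{-1}+|\zeta|_0+|\zeta|_0|\zeta|_1\big),\qquad|F_2|_0\le C|\zeta|_1.
\]
Take the $E^0$ scalar product of \eqref{zeta} with $\zeta$. The dispersive part of $P$ is skew-adjoint. Using \eqref{Ginv} on $E^{-1}$ and $E^0$, we get
\[
\frac12\frac d{dt}|\zeta|_0^2+\frac\varepsilon2|\zeta|_1^2\le C\big(N^{-1}+|\zeta|_0\big)|\zeta|_1+C_*|\zeta|_0|\zeta|_1^2,
\]
with $C_*$ independent of $N$. As long as $C_*|\zeta|_0\le\varepsilon/8$, Young's inequality yields
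\[
\frac d{dt}|\zeta|_0^2+\frac\varepsilon2|\zeta|_1^2\le C\big(N^{-2}+|\zeta|_0^2\big).
\]
By Gronwall's lemma and continuity, for $N$ large the solution exists on $[0,\delta]$ and
\begin{equation}\label{E0}
\sup_{[0,\delta]}|\zeta|_0^2+\int_0^\delta|\zeta|_1^2\,dt\le CN^{-2}.
\end{equation}

\emph{Step 3: higher derivatives.} Let $1\le\sigma\le m+1$ be an integer. For fixed $N$, the operators $A$ and $A'$ gain one derivative in the scale $E^\sigma$, and $D$ is bounded on each $E^\sigma$. From $z=(I+\varepsilon G)\zeta+Az$ we get $|z|_\sigma\le C_N|\zeta|_\sigma$ by induction. Since $H^\sigma_xH^m_y$ is an algebra,
\[
|F|_{\sigma-1}\le C_N\big(|\zeta|_\sigma+|\zeta|_\sigma^2+|r|_{\sigma-1}\big).
\]
The $E^\sigma$ scalar product of \eqref{zeta} with $\zeta$, and \eqref{Ginv} on $E^{\sigma-1}$, give
\begin{equation}\label{Esig}
\frac d{dt}|\zeta|_\sigma^2+\frac\varepsilon2|\zeta|_{\sigma+1}^2\le C_N\big(1+|\zeta|_\sigma^2\big)|\zeta|_\sigma^2+C_N|r|_{\sigma-1}^2.
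\end{equation}
A bound on $\int|\zeta|_\sigma^2\,dt$ therefore gives, by Gronwall's lemma, bounds on $\sup|\zeta|_\sigma$ and $\int|\zeta|_{\sigma+1}^2\,dt$. Starting from \eqref{E0}, we conclude that
\begin{equation}\label{Ehigh}
\|\zeta\|_{L^\infty(0,\delta;E^{m+1})}+\|\zeta\|_{L^2(0,\delta;E^{m+2})}\le C_N.
\end{equation}

On $[\delta_0,\delta]$ we have $W=0$, $V=v$ and $r=0$, so there the constant in \eqref{Esig} is independent of $N$. Fix $\delta_0<\delta_1<\dots<\delta_m<\delta$. Suppose that $1\le\sigma\le m$ and $\int_{\delta_{\sigma-1}}^\delta|\zeta|_\sigma^2\,dt\le CN^{-2}$, which holds for $\sigma=1$ by \eqref{E0}. Then $|\zeta|_\sigma^2\le CN^{-2}$ at some time in $[\delta_{\sigma-1},\delta_\sigma]$. Applying \eqref{Esig} from that time on, we obtain
\[
\sup_{[\delta_\sigma,\delta]}|\zeta|_\sigma^2+\int_{\delta_\sigma}^\delta|\zeta|_{\sigma+1}^2\,dt\le CN^{-2}.
\]
By induction,
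\begin{equation}\label{Eend}
|\zeta(\delta)|_m\le C/N.
\end{equation}

\emph{Step 4: conclusion.} Fix $N$ large. By \eqref{Ehigh} and the equation, the Galerkin solutions are bounded in $L^\infty H^m$ and their time derivatives are bounded in $L^2L^2$. As $n\to\infty$, a subsequence converges strongly in $C([0,\delta];L^2)$ and weakly in $L^2E^{m+2}$. The limit solves \eqref{zeta} and satisfies \eqref{Ehigh} and \eqref{Eend}.

Define $z$ and $f_1$ by \eqref{change}. Then $z\in L^\infty E^{m+1}$, $\partial_tz\in L^2L^2$ and $f_1\in L^2H^m_0$. Since $m\geq3$, the identities of Step 1 hold in $L^2L^2$. Thus $u=U+z$ satisfies \eqref{KP} with $f=f_0+f_1$. Moreover $Pu=f-u\px u\in L^2H^m_0$, so $u\in X^m([0,\delta])$ by \eqref{lin}, and $u$ is the solution described in Section 2. Finally, $u(\delta)=v(\delta)+(I+\varepsilon G)\zeta(\delta)$, whence
\[
\|u(\delta)\|_{H^m}\le\eta/2+C/N<\eta
\]
for $N$ large. This proves Proposition \ref{approx}, and with it Theorem \ref{main}.
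\end{proof}

\subsection{The KdV equation}

\begin{proof}[Proof of Theorem \ref{kdv}]
Take $\chi=\chi(x)$. All constructions of Sections 3 and 4 then take place among functions independent of $y$. This proves the theorem when the common mean $c$ of $u_0$ and $u_1$ is zero.

In general, $u-c$ solves the same equation with $P$ replaced by $P+c\px$, that is, with $\varphi(k)=k^3-ck$. Proposition \ref{cauchy} carries over by the change of variable $x\mapsto x-ct$. The function $\Omega$, the identity \eqref{NF} and the symmetry $(t,x)\mapsto(T-t,-x)$ are unchanged. In Lemma \ref{aux}, $f_*$ acquires the term $c\mu\,\px q$, which has zero mean and vanishes outside $\supp\chi$. In Lemma \ref{wkb} we take $\theta=Nx+(N^3-cN)t$. Then $R_j$ acquires the term $c\,\px a_j$, which is $O(1)$ for $j\ne0$ and is part of $Pv$ for $j=0$. We still have $PW=2N\alpha'\cos\theta$, and the coefficients in Lemma \ref{ops} change only through the replacement of $N^3t$ by $(N^3-cN)t$. The proof therefore applies.
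\end{proof}

\section{Non controllability when a horizontal circle is missed}

The linear obstruction comes from the waves $e^{iNx}\psi(y)$, which hardly move in $y$ when $N$ is large. We show that the nonlinearity cannot excite them. For a solution $u$ of \eqref{KP}, set
\[
\mathcal N_{N,l}(t)=\int_0^te^{-it'\varphi(N,l)}\,\widehat{\px(u^2)}(t',N,l)\,dt'.
\]

\begin{proposition}\label{decay}
Let $R,T>0$. Over all $t\in[0,T]$ and all solutions with $\|u_0\|_{L^2}+\|f\|_{L^2(0,T;L^2)}\le R$, the supremum of $|\mathcal N_{N,l}(t)|$ is bounded independently of $(N,l)$. For each fixed $l$, it tends to $0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
By the $L^2$ bound, we may subdivide $[0,T]$ and assume that $T\le1$ and $\|u\|_{X^0([0,T])}\le C$. By \eqref{lin} and \eqref{bil},
\[
|\mathcal N_{N,l}(t)-\mathcal N_{N,l}(t')|\le C|t-t'|^\nu.
\]
This gives the first assertion. Fix $l$ and put $\xi=(N,l)$. Since $\mathcal N_{N,l}(0)=0$, the Arzel\`a--Ascoli theorem reduces the second assertion to showing that
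$I_N:=\int\phi\,\mathcal N_{N,l}'\,dt\to0$,
uniformly in $u$, for each $\phi\in C_c^\infty(0,T)$.

For a frequency $\xi'=(k',l')$, let $c_{\xi'}(t)=e^{-it\varphi(\xi')}\widehat u(t,\xi')$. On $(0,T)$ we have
\begin{equation}\label{ode}
c_{\xi'}'=e^{-it\varphi(\xi')}\Big(\widehat f-\frac{ik'}2\widehat{u^2}\Big)(t,\xi'),\qquad|\widehat{u^2}(t,\xi')|\le C.
\end{equation}
By Proposition \ref{cauchy}, the $c_{\xi'}$ have extensions to $\R$ whose norms $d_{\xi'}$ in $H^{1/2}(\R)$ satisfy $\sum d_{\xi'}^2\le C$. We shall use the inequality
\begin{equation}\label{mod}
\Big|\int_\R e^{-it\tau}\prod_{j=1}^n h_j(t)\,dt\Big|\le C\langle\tau\rangle^{-1/2}\prod_{j=1}^n\|h_j\|_{H^{1/2}},\qquad n=2,3.
\end{equation}
To see it, assume as we may that the $\widehat{h_j}$ are nonnegative, and note that one factor has frequency at least $|\tau|/n$. Put this factor in $L^2$, and the others in $L^2$ if $n=2$ or in $L^4\supset H^{1/2}$ if $n=3$.

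\emph{Step 1: truncation.} Write $\Omega_j=\Omega(\xi_j,\xi-\xi_j)$. By \eqref{res}, $|\Omega_j|\ge3N|k_j||N-k_j|\ge N^2$. We have
\[
I_N=iN\sum_{k_1\neq0,N}\int\phi\,e^{-it\Omega_1}c_{\xi_1}c_{\xi-\xi_1}\,dt.
\]
Let $\beta\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$, and let $M\geq1$. By \eqref{mod}, inserting the factor $\beta(\Omega_1/(MN^2))$ in the sum changes $I_N$ by at most $CM^{-1/2}$. So it suffices to show that the truncated sum $I_N^M$ tends to zero for fixed $M$. From now on constants may depend on $M$, and $N$ is large.

In $I_N^M$, one of $k_1$ and $N-k_1$ is bounded. By symmetry, $I_N^M$ is twice the sum over $|k_1|<N/2$. Define
\[
\kappa(\xi_1)=\frac{\beta(\Omega_1/(MN^2))}{\Omega_1}\quad\text{if }|k_1|<N/2,\qquad\kappa(\xi_1)=0\quad\text{otherwise}.
\]
Then $|\kappa|\le CN^{-2}$. On the support $\Sigma$ of $\kappa$, \eqref{res} gives $|k_1|\le C$ and $|l_1|\le CN$. Hence $\#\Sigma\le CN$.

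\emph{Step 2: integration by parts.} We have
\[
I_N^M=2N\sum_{\xi_1}\kappa(\xi_1)\int e^{-it\Omega_1}\big(\phi\,c_{\xi_1}c_{\xi-\xi_1}\big)'\,dt.
\]
Insert \eqref{ode}. The terms containing $\phi'$ or $\widehat f$ are at most $C/N$, by the Cauchy--Schwarz inequality. The nonlinear part of $c_{\xi_1}'$ contributes at most
$CN^{-1}\sup_t\sum_{\xi_1\in\Sigma}|c_{\xi-\xi_1}(t)|\le CN^{-1/2}$.
The nonlinear part of $c_{\xi-\xi_1}'$ gives an absolutely convergent sum, which after symmetrization equals
\begin{equation}\label{tri}
-\frac i3\sum_{\xi_1+\xi_2+\xi_3=\xi}\big(p(\xi_1)+p(\xi_2)+p(\xi_3)\big)\int\phi\,e^{-it\Phi}c_{\xi_1}c_{\xi_2}c_{\xi_3}\,dt.
\end{equation}
Here $p(\xi_j)=N(N-k_j)\kappa(\xi_j)$ and $\Phi=\varphi(\xi)-\varphi(\xi_1)-\varphi(\xi_2)-\varphi(\xi_3)$.

\emph{Step 3: a cancellation.} We claim that
\begin{equation}\label{cancel}
|p(\xi_1)+p(\xi_2)+p(\xi_3)|\,\langle\Phi\rangle^{-1/2}\le C/N.
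\end{equation}
Since $p$ is bounded, we may assume that $|\Phi|\le N^2$ and, by symmetry, that $\xi_1\in\Sigma$. From $\Phi=\Omega_1+\Omega(\xi_2,\xi_3)$ we get $|\Omega(\xi_2,\xi_3)|\le CN^2$. Also $k_2+k_3=N+O(1)$ and $l_2+l_3=O(N)$. The first term of \eqref{res} shows that one of $k_2,k_3$, say $k_2$, is bounded. The second term then gives $l_2=O(N)$, because $l_2k_3-l_3k_2=l_2(k_2+k_3)-(l_2+l_3)k_2$. In particular $k_3>N/2$ and $p(\xi_3)=0$.

The four frequencies $\xi$, $\xi-\xi_1$, $\xi-\xi_2$, $\xi-\xi_1-\xi_2$ have the form $(N+O(1),O(N))$. At each of them the transverse part of $\varphi$ is $O(N)$, and the second difference of the cubic part is $O(N)$ as well. Therefore
\[
\Phi-\Omega_1-\Omega_2=-\varphi(\xi)+\varphi(\xi-\xi_1)+\varphi(\xi-\xi_2)-\varphi(\xi-\xi_1-\xi_2)=O(N).
\]
For $j=1,2$ we have $p(\xi_j)=\Theta(\Omega_j/N^2)+O(1/N)$, where $\Theta(\tau)=\beta(\tau/M)/\tau$ is odd and Lipschitz on $\{|\tau|\ge1\}$. Hence
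\[
|p(\xi_1)+p(\xi_2)|\le C\frac{|\Omega_1+\Omega_2|}{N^2}+\frac CN\le C\frac{|\Phi|}{N^2}+\frac CN.
\]
As $|\Phi|\le N^2$, this proves \eqref{cancel}.

By \eqref{mod} and \eqref{cancel}, the sum \eqref{tri} is at most
\[
\frac CN\sum_{\xi_1\in\Sigma}d_{\xi_1}\sum_{\xi_2+\xi_3=\xi-\xi_1}d_{\xi_2}d_{\xi_3}\le\frac CN(\#\Sigma)^{1/2}\le CN^{-1/2}.
\]
Thus $I_N^M\to0$ uniformly in $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
Let $\mathcal R_n$ be the set of states $u(T)$ with $T\le n$ and $\|h\|_{L^2(0,T;L^2)}\le n$. It suffices to prove that each $\mathcal R_n$ is nowhere dense. Let $\eta>0$. Choose a real $\psi\in C^\infty(\T)$ with $\|\psi\|_{L^2}=1$, supported where $|\varrho|\le\eta$, and put $e_N=e^{iNx}\psi(y)$. By Duhamel's formula,
\begin{multline*}
\langle u(T),e_N\rangle=\langle S(T)u_0,e_N\rangle+\int_0^T\langle h(t),\varrho\,S(t-T)e_N\rangle\,dt\\
-\frac12\sum_l\overline{\widehat\psi(l)}\,e^{iT\varphi(N,l)}\mathcal N_{N,l}(T).
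\end{multline*}
The first term is at most $\|\widehat{u_0}(N,\cdot)\|_{\ell^2}$, which tends to zero. The last term tends to zero uniformly on $\mathcal R_n$, by Proposition \ref{decay} (extend $h$ by zero to $(0,n)$) and dominated convergence. For the second term, note that $\|S(t)e_N-e^{itN^3}e_N\|_{L^2}\le|t|N^{-1}\|\psi''\|_{L^2}$ and $\|\varrho e_N\|_{L^2}\le\eta$. It follows that
\[
\limsup_{N\to\infty}\ \sup_{w\in\overline{\mathcal R_n}}|\langle w,e_N\rangle|\le\eta\,n^{3/2}.
\]
Suppose that $\overline{\mathcal R_n}$ contains a closed ball with center $w_0$ and radius $a>0$. Then it contains $w_0+a\cos(Nx)\psi(y)$, whose scalar product with $e_N$ tends to $a/2$. Hence $a\le2\eta n^{3/2}$ for every $\eta>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
Assume (1), and let $f$ be given by Theorem \ref{main} with $s=0$. Since $g$ is bounded below on the support of $f$, the function $h=f/g$, extended by zero, is square integrable. As $[gh]=[f]=0$, we have $\mathcal Gh=f$. This proves (2), and (2) clearly implies (3).

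If (1) fails, the continuous function $\varrho(y)=\max_xg(x,y)$ has a zero. We have $[\mathcal Gh]=0$ and, by the Cauchy--Schwarz inequality, $\|\mathcal Gh(\cdot,y)\|_{L^2_x}\le2\varrho(y)\|h(\cdot,y)\|_{L^2_x}$. Thus $\mathcal Gh=\varrho(y)\tilde h$ with $\tilde h\in L^2(0,T;L^2_0)$. By Theorem \ref{negative} and Baire's theorem, (3) fails.
\end{proof}

\end{document}
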